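# Diffeomorphism classification of positively curved manifolds with symmetry rank above a quarter of the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every $\epsilon>0$ and all large $n$, a closed simply connected $n$-manifold of positive sectional curvature and symmetry rank at least $(\frac14+\epsilon)n$ is diffeomorphic to the standard sphere or the standard complex projective space, with the possible exception of the Kervaire sphere when $n\equiv1\pmod 4$. Up to a sublinear error, this is the whole range of Wilking's homotopy classification.

## 0. Introduction

The symmetry rank of a Riemannian manifold is the rank of its isometry group. One aim of the Grove symmetry program is to recognize a positively curved manifold from the assumption that this number is large (cf. [Gro], [Se]).

For a closed simply connected $n$-manifold $M$ of positive sectional curvature, the known answers become weaker as the rank drops. Grove and Searle showed that the rank is at most $[\frac{n+1}2]$, and that in the case of equality $M$ is *diffeomorphic* to $S^n$ or $\mathbb CP^{n/2}$ ([GS]). Fang and Rong obtained a *homeomorphism* classification for rank $[\frac{n-1}2]$ and $n\ge8$ ([FR]). Wilking showed that for $n\ge10$ and rank at least $\frac n4+1$, $M$ is homeomorphic to $S^n$ or $\mathbb HP^{n/4}$, or *homotopy equivalent* to $\mathbb CP^{n/2}$ ([Wi]). In the last case Dessai and Wilking determined the Pontryagin classes ([DW]). Fang and Rong asked how far down into Wilking's range a homeomorphism classification extends.

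Later work draws conclusions about cohomology and the Euler characteristic from much smaller tori ([KWW], [NW]), but does not concern the smooth structure. That structure is a real issue: recent preprints construct positively curved exotic spheres in infinitely many dimensions ([HLY], [Ga]).

Our main result is that, in high dimensions, nearly all of Wilking's range admits a classification up to diffeomorphism.

**Theorem A.** *For every $\epsilon>0$ there is an $n(\epsilon)$ with the following property. Let $M$ be a closed simply connected manifold of dimension $n\ge n(\epsilon)$, with positive sectional curvature and symmetry rank at least $(\frac14+\epsilon)n$. Then $M$ is diffeomorphic to $S^n$ or $\mathbb CP^{n/2}$, or else $n\equiv1\pmod4$ and $M$ is diffeomorphic to the Kervaire sphere.*

The error term comes from stable homotopy theory. Let $g(n)$ be the vanishing curve of the Adams–Novikov spectral sequence, defined in Section 1d. The nilpotence theorem gives $g(n)=o(n)$.

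**Theorem B.** *Let $M$ be a closed positively curved $n$-manifold of symmetry rank at least $\frac n4+g(n)+7$.*

*(0.1.1) If $M$ is homotopy equivalent to $\mathbb CP^{n/2}$, then it is diffeomorphic to $\mathbb CP^{n/2}$.*

*(0.1.2) If $M$ is a homotopy sphere, then it is diffeomorphic to $S^n$ or, when $n\equiv1\pmod4$, possibly to the Kervaire sphere.*

The constant $\frac14$ is also a barrier on the topological side. The link of $z_0^5+z_1^3+z_2^2+\dots+z_{2k}^2$ is an exotic sphere of dimension $n=4k-1$ for $k\ge2$ ([Bri]), and a torus of rank $k=\frac{n+1}4$ acts on it smoothly and effectively.

We give no explicit value for $n(\epsilon)$, and two questions remain open.

**Problem 0.2.** Can the Kervaire sphere be removed from Theorem A?

**Problem 0.3.** Does a diffeomorphism classification hold for ranks between $\frac n4+1$ and $\frac n4+g(n)+7$?

Here is an outline of the proof for a homotopy sphere. Like [FR], we study many fixed point sets at once. Unlike [FR], we cannot describe the whole singular set, and we use only the orbits of dimension at most about $g(n)$. There are two main steps.

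(0.4.1) These orbits can be removed by an equivariant framed cobordism (Theorem 4.1).

(0.4.2) A framed torus manifold all of whose orbits have dimension greater than $g(n)$ is a framed boundary (Theorem 5.1).

The rank assumption enters (0.4.1) through a count. A torus of rank $r$ well above $\frac n4$ has far fewer than $2r$ weights, so they cannot all come in pairs. As a result, every stratum of small rank has codimension $2$ in another stratum, and the soul argument of [GS] shows that both are linear spheres. There is no canonical choice of the larger stratum, and the main difficulty is to make the choices compatible.

For (0.4.2), each orbit dimension raises the Adams–Novikov filtration by one, so the nilpotence theorem applies. Surgery then finishes the proof, with an additional signature computation when $n\equiv3\pmod4$.

Several ideas are borrowed. A relation between torus actions and Adams filtration appears in [Kn], and vanishing lines are applied to smooth structures in [BHS]. The maps of Section 3 are the transverse linear isovariant maps of [BQ]. Lemma 2.3 is a matching in the sense of discrete Morse theory ([Fo]). Lemma 4.2 adapts an argument of Atiyah ([At], Lecture 7), and Lemma 7.2 is a case of the fixed point formula for the signature (cf. [KR], [Br2]).

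Section 1 lists the results we quote. Section 2 describes the strata of small rank, and Section 3 compares them with a linear action. Sections 4 and 5 prove (0.4.1) and (0.4.2). Section 6 derives Theorems A and B, apart from the signature computation, which occupies Section 7.

## 1. Preliminaries

### a. Smooth structures

**Theorem 1.1 ([KM]).** *Let a homotopy $n$-sphere $\Sigma$, $n\ge5$, bound a compact stably parallelizable manifold $W$. If $n$ is even, or if $n\equiv3\pmod4$ and $\operatorname{sign}W=0$, then $\Sigma$ is diffeomorphic to $S^n$. If $n\equiv1\pmod4$, then $\Sigma$ is diffeomorphic to $S^n$ or the Kervaire sphere.*

**Theorem 1.2 ([Bro]).** *If a homotopy equivalence $M\to\mathbb CP^m$, $m\ge3$, is normally cobordant to the identity, then $M$ is diffeomorphic to $\mathbb CP^m$.*

### b. Torus actions

We write $T_y$ for an isotropy group, $X^H$ for a fixed point set, $X_{hT}$ for the Borel construction and $\tau X$ for a tangent bundle. The empty set is a sphere of dimension $-1$.

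**Theorem 1.3 (Smith, Borel; cf. [Br1], [Hs]).** *Let a torus $T$ act smoothly on an integral homology sphere $\Sigma$. The fixed point set of a subtorus is an integral homology sphere, and that of a subgroup of prime order $p$ is a mod $p$ homology sphere. Moreover,*
$$\dim\Sigma-\dim\Sigma^T=\sum_H(\dim\Sigma^H-\dim\Sigma^T),$$
*where $H$ runs over the subtori of corank one. All terms are even.*

### c. Positive curvature

**Theorem 1.4 ([GS], Lemma 1.1 and the proof of Theorem 1.2).** *Let a circle act effectively and isometrically on a closed connected positively curved manifold, with a fixed component $N$ of codimension $2$. There is a unique orbit $O$ at maximal distance from $N$. A gradient-like vector field, radial near $N$ and $O$, exhibits the manifold as the union of their normal disc bundles.*

By averaging the vector field, we can make this decomposition invariant under any torus of isometries containing the circle.

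**Theorem 1.5 ([Wi], Theorem 2; cf. [Se], Theorem 6.1).** *A closed simply connected positively curved $n$-manifold with $n\ge10$ and symmetry rank greater than $\frac n4+1$ is homotopy equivalent to $S^n$ or $\mathbb CP^{n/2}$.*

The strict inequality excludes $\mathbb HP^{n/4}$, which occurs only in rank $\frac n4+1$.

### d. Complex cobordism

Let $I$ be the fibre of the unit map $\mathbb S\to MU$. Define $g(n)$ to be the least integer $s\ge2$ such that
$$\pi_i(Q\wedge I^{\wedge s})\to\pi_i(Q)$$
is zero for every connective spectrum $Q$ and every $i\le n$.

**Theorem 1.6 (Hopkins–Smith).** *$g(n)/n\to0$ as $n\to\infty$.*

This is a strong form of the nilpotence theorem [DHS]. It is recorded for one prime at a time, with $BP$ in place of $MU$, in [BHS, Appendix B] and [Ma]. The integral version follows: the fibre of $\mathbb S_{(p)}\to BP$ has its first cell in dimension $2p-3$, so the $p$-local function is at most $\frac n{2p-3}+1$, which deals with all large primes at once.

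**Theorem 1.7 ([La]).** *For a compact abelian Lie group $L$, the ring $MU^*(BL)$ is concentrated in even degrees.*

## 2. Singular Strata of Small Rank

From now on $M$ is as in Theorem B, and
$$s=g(n),\qquad t=s+5.$$
To treat both cases together, we introduce a homotopy sphere $\Sigma$, a torus $T$ acting effectively on it, and a subgroup $\Gamma\subset T$ acting freely with $\Sigma/\Gamma=M$.

(2.0.1) If $M$ is a homotopy sphere, put $\Sigma=M$ and $\Gamma=1$, and let $T$ be a maximal torus of isometries. If it has no fixed point, replace it by a subtorus of corank one that has a fixed point (Theorem 1.3).

(2.0.2) If $M\simeq\mathbb CP^m$, let $\Sigma\to M$ be the circle bundle whose Euler class generates $H^2(M)$, and let $\Gamma$ be its structure group. Let $T$ be the product of $\Gamma$ and a lift to $\Sigma$ of a maximal torus of isometries ([HY]).

### a. Weights and flats

For each subtorus $H$ of corank one, take $\frac12(\dim\Sigma^H-\dim\Sigma^T)$ copies of a nontrivial character vanishing on $H$. Call the resulting family $E$ the *weights*. Repeated members count as different elements.

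A *flat* is the set of all weights in some linear subspace of the rational character space. Its *rank* is the dimension of its span. We write $\overline A$ for the smallest flat containing $A\subset E$. For a flat $F$, let $H_F$ be the identity component of the common kernel of its weights, and put $\Sigma_F=\Sigma^{H_F}$.

Let $H$ be any subtorus and $F$ the set of weights vanishing on it. By Theorem 1.3, $\Sigma_F\subset\Sigma^H$ are homology spheres of the same dimension $\dim\Sigma^T+2|F|$, so they are equal. It follows that $\Sigma_F\cap\Sigma_G=\Sigma_{F\cap G}$, and that the identity component of every isotropy group is some $H_F$. Hence the union of the orbits of dimension at most $j$ is
$$\Sigma^{(j)}=\bigcup_{\operatorname{rk}F\le j}\Sigma_F .$$

Since the action is effective, $E$ has rank $r=\dim T$. In case (2.0.1) we have $r\ge\frac n4+s+6$ and $|E|\le\frac n2$. In case (2.0.2) we have $r\ge\frac n4+s+8$ and $|E|=\frac n2+1$. In both cases
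$$2r-|E|>2t.\tag{2.0.3}$$

We call a weight $a\notin F$ *free over* $F$ if $F\cup a$ is a flat. It is then free over every flat $G\subset F$, and the flats contained in $F\cup a$ are these $G$ and the $G\cup a$.

**Lemma 2.1.** *Every flat of rank at most $2t$ has a free weight.*

*Proof.* Let $F$ have rank $j\le 2t$. The flats of rank $j+1$ containing $F$ partition $E\setminus F$, and there are at least $r-j$ of them. By (2.0.3), $|E\setminus F|\le|E|-j<2(r-j)$. So one of them adds a single weight to $F$. ∎

### b. The linear model

The next lemma is the only use of curvature in the proof of Theorem B.

**Lemma 2.2.** *If $a$ is free over $F$, then $Y=\Sigma_{F\cup a}$ is equivariantly diffeomorphic to the unit sphere of a representation of $T$.*

*Proof.* This is clear if $\dim Y\le2$, so assume $\dim Y\ge3$. Then $\Sigma_F$ is connected and has codimension $2$ in $Y$. The torus $H_F$ acts on $Y$ through an effective circle $C$. For each prime $p$, the fixed point set of $\mathbb Z_p\subset C$ is a mod $p$ homology sphere having $\Sigma_F$ as a component. So $C$ acts freely on $Y\setminus\Sigma_F$.

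The quotient $Y/\Gamma$ is a fixed component of a torus acting on $M$, so it is totally geodesic. Apply Theorem 1.4 to it and lift the decomposition to $Y$. Then $Y$ is equivariantly the union of the normal disc bundles of $\Sigma_F$ and of an orbit $O$ of $\Gamma\times C$. By Alexander duality, $O\simeq Y\setminus\Sigma_F$ has the homology of a circle. Hence $O$ is a circle on which $C$ acts simply transitively.

The effective group on $Y$ is therefore $L\times C$, where $L$ is the isotropy group of $O$. The disc bundle of $O$ is $C\times D(W)$ for a representation $W$ of $L$. Its boundary $C\times S(W)$ is the normal circle bundle of $\Sigma_F$, with $C$ rotating the fibres. So the other disc bundle is $D^2\times S(W)$, and
$$Y\cong C\times D(W)\cup D^2\times S(W)\cong S(W\oplus\mathbb C).\qquad∎$$

In particular $\Sigma_P$ is a linear sphere for every flat $P$ of rank one. Write it as $S(V_\emptyset\oplus W_P)$, where $V_\emptyset$ is trivial of dimension $\dim\Sigma^T+1$. Put
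$$V=V_\emptyset\oplus\bigoplus_PW_P,\qquad V_F=V^{H_F},\qquad S=S(V),\qquad S_F=S(V_F),\qquad D_F=D(V_F).$$
Then $\dim S=\dim\Sigma$, and we may take the weights to be those of $V$. In case (2.0.2), $\Gamma$ acts freely on $S$, and we choose the complex structure so that it acts by scalars. Thus $S/\Gamma=\mathbb CP^m$.

A torus representation is determined by the dimensions of the fixed point sets of closed subgroups. So the representation in Lemma 2.2, whose rank one parts are the $W_P$, is $V_{F\cup a}$:
$$\Sigma_{F\cup a}\cong S(V_F\oplus\mathbb C_a).\tag{2.2.1}$$
Since $a$ is not in the span of $F$, the torus $T$ acts here through $T_F\times S^1$, where $T_F$ is its image in $O(V_F)$ and $S^1$ rotates $\mathbb C_a$. Projection to $V_F$ identifies the quotient by $S^1$ with $D_F$. For $G\subset F$, it sends $\Sigma_{G\cup a}$ onto $D_G$. We put
$$D_F^{\rm sing}=\bigcup_{G\subsetneq F}D_G .$$

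### c. An order on the strata

**Lemma 2.3.** *There is a finite sequence of pairs of flats $(F_i,F_i\cup a_i)$, with $a_i$ free over $F_i$ and $\operatorname{rk}F_i\le t$, such that:*

*(2.3.1) The pairs are disjoint, and every flat of rank at most $t$ occurs in one of them.*

*(2.3.2) Every flat contained in $F_i\cup a_i$, other than $F_i$ and $F_i\cup a_i$, occurs in an earlier pair.*

*Proof.* Call $b\in F$ a *coloop* of the flat $F$ if it is not in the span of $F\setminus b$. Removing all coloops leaves a flat $c(F)$, the union of the minimal dependent subsets of $F$. The operation $c$ is monotone and idempotent, and it is unaffected by adding a free weight.

Fix a free weight $a(G)$ for each flat $G$ of rank at most $2t$. Given a flat $F$, run the following process, starting from $G_0=\emptyset$. Put
$$b_k=a(G_k),\qquad F^k=\overline{F\cup G_k\cup b_k}.$$
If $b_k$ is a coloop of $F^k$, stop. Otherwise put $G_{k+1}=c(F^k)$.

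In the second case $G_{k+1}$ contains $G_k\cup b_k$. It does so properly, because $G_k\cup b_k$ is a flat with a coloop. Also $G_k\subset\overline{F\cup\{b_0,\dots,b_{k-1}\}}$. Therefore
$$2k\le\operatorname{rk}G_k\le\operatorname{rk}F+k.$$
If $\operatorname{rk}F\le t$, it follows that every $G_k$ has rank at most $2t$ and that the process stops, say at step $k$ with $a=b_k$. Both $F\setminus a$ and $F\cup a$ are flats, and we take them as the pair of $F$.

For $j<k$ we have $G_j\cup b_j\subset G_k\subset F^k\setminus a$. So adding $a$ to $F$, or removing it, only adds or removes a coloop of $F^j$. Hence both members of the pair run through the same process. This proves (2.3.1).

Order the pairs lexicographically by the sequence $(|G_1|,\dots,|G_k|,0,0,\dots)$, and break ties by the rank of the smaller member. Let $(F,F\cup a)$ be a pair and $F'\subsetneq F\cup a$ a flat. Compare the processes for $F'$ and $F\cup a$ at a step $j$ where they have the same $G_j$. By monotonicity of $c$, if the process for $F'$ continues, then so does that for $F\cup a$, and $G_{j+1}(F')\subset G_{j+1}(F\cup a)$.

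So the sequence of $F'$ is at most that of $F\cup a$. If they are equal, both processes stop with the same weight $a$, and the smaller member $F'\setminus a$ is contained in $F$. Unless $F'=F$, its pair comes earlier. ∎

The first pair is $(\emptyset,\{a_0\})$. Let $\mathcal J$ be the set of flats in the pairs with $\operatorname{rk}F_i\le s+3$. This subsequence still satisfies (2.3.2). Let $\Sigma_{\mathcal J}$ and $S_{\mathcal J}$ be the unions of the corresponding strata, so that
$$\Sigma^{(s+3)}\subset\Sigma_{\mathcal J}\subset\Sigma^{(s+4)}.$$

**Corollary 2.4.** *The orbit spaces $\Sigma_{\mathcal J}/T$ and $S_{\mathcal J}/T$ are contractible.*

*Proof.* The first pair contributes the disc $D_\emptyset$. By (2.2.1) and (2.3.2), each later pair attaches $D_F/T$ along $D_F^{\rm sing}/T$. Both are cones. ∎

## 3. Linearization Along The Strata

Let $z:X\to X'$ be a smooth equivariant map. We call it *regular at* $y$ if $T_{z(y)}=T_y$ and $dz$ maps the sum of the nontrivial $T_y$-isotypic components of $\tau_yX$ isomorphically onto that of $\tau_{z(y)}X'$. Nothing is required of the trivial components. Composites of regular maps are regular, and so are their restrictions to fixed point sets.

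This section proves the following.

**Theorem 3.1.** *There is a regular map $f$ from an invariant neighborhood of $\Sigma^{(s+4)}$ to $S$ which maps $\Sigma_{\{a_0\}}$ diffeomorphically onto $S_{\{a_0\}}$.*

**Lemma 3.2.** *Let $(X,X')$ be $(\Sigma,V)$ or $(D_F,V_F)$, and write $X_G=X^{H_G}$.*

*(3.2.1) The set of points where an equivariant map $z:X\to X'$ is regular is open.*

*(3.2.2) Suppose $T_y$ has identity component $H_G$ and $X_G\ne X$. If $X_{G^+}\to X'_{G^+}$ is regular at $y$ for every flat $G^+\supset G$ of rank $\operatorname{rk}G+1$ (contained in $F$, in the second case), then $z$ is regular at $y$.*

*(3.2.3) Smooth equivariant maps from some of the $X_G$ to a representation, which agree on intersections, have a common smooth equivariant extension to $X$.*

*Proof.* (3.2.1) Let $L=T_y$. Near $y$ and $z(y)$, the two manifolds are products $A\times B$ and $A'\times B'$. Here $L$ acts trivially on $A,A'$ and linearly without fixed vectors on $B,B'$, and all nearby isotropy groups lie in $L$. For $p\in A$ near $y$, the $B'$-component of $z$ on $\{p\}\times B$ is an $L$-equivariant diffeomorphism near $0$. This gives regularity near $y$.

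(3.2.2) The normal space of $X_G$ at $y$ is the direct sum of its normal spaces in the $X_{G^+}$, and likewise for $X'$. Different summands have no $H_G$-weight in common, so $dz$ preserves the decomposition.

(3.2.3) In a linear chart at a point, the $X_G$ are sums of isotypic components, so the orthogonal projections $p_G$ onto them commute. The inclusion–exclusion expression $\big(1-\prod_G(1-p_G^*)\big)z$ involves only the given values and defines a local extension. Patch these together by a partition of unity and average. ∎

**Lemma 3.3.** *Let $F\ne\emptyset$. Any compatible family of regular maps $\zeta:D_G\to V_G$, $G\subsetneq F$, extends to a regular map $D_F\to V_F$.*

*Proof.* If $F$ has rank one, take the product of $\zeta:D_\emptyset\to V_\emptyset$ with the identity of $W_F$. So assume $\operatorname{rk}F\ge2$.

We use the following compression for a nonempty flat $G$. For any positive smooth invariant function $h\le1$, the map $\rho(v)=h(v)v$ is a regular self-map of $D_G$, because $dh$ vanishes on the nontrivial isotypic components. Since $D_G^{\rm sing}$ is a cone, we can choose $h$ so that $\rho$ is the identity near $D_G^{\rm sing}$ and has image in any prescribed neighborhood of $D_G^{\rm sing}$. It is enough to take $h=1$ very near this set and $h$ small outside a small neighborhood of it.

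Extend $\zeta$ smoothly to $D_F$ by (3.2.3). By (3.2.2), the extension is regular along $D_G$ whenever $\operatorname{rk}G\le\operatorname{rk}F-2$.

Now let $G\subset F$ have rank $\operatorname{rk}F-1$. For $v\in D_G$, let $\beta(v)$ be the derivative of $\zeta$ along the orthogonal complement of $V_G$ in $V_F$. It is an endomorphism of that complement, and it is invertible for $v$ near $D_G^{\rm sing}$. Choose a compression $\rho$ of $D_G$ into the set where $\beta$ is invertible. For $v\in V_G$ and $w\perp V_G$, add to $\zeta(v+w)$ the term
$$\chi(v+w)\big(\beta(\rho(v))-\beta(v)\big)w.$$
Here $\chi$ is an invariant cutoff function, equal to $1$ on the support of $\beta\circ\rho-\beta$ in $D_G$, whose own support misses the other discs of rank $\operatorname{rk}F-1$. This does not change $\zeta$ on $D_F^{\rm sing}$, and it replaces $\beta$ by the invertible $\beta\circ\rho$.

After doing this for each such $G$, the map $\zeta$ is regular along $D_F^{\rm sing}$, and hence near it by (3.2.1). Compose it with a compression of $D_F$ into this neighborhood. ∎

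*Proof of Theorem 3.1.* We construct compatible regular maps $z:\Sigma_F\to V_F$ for the flats in Lemma 2.3, one pair at a time. On $\Sigma_{\{a_0\}}$ we take an equivariant diffeomorphism onto $S_{\{a_0\}}$.

Consider a later pair $(F,F\cup a)$, and use coordinates $(v,w)\in V_F\oplus\mathbb C_a$ from (2.2.1). By (2.3.2), the part of $\Sigma_{F\cup a}$ on which $z$ is already defined is the union of the $\Sigma_{G\cup a}$ with $G\subsetneq F$. Equivariance under the circle that rotates $w$ shows that there
$$z(v,w)=(\zeta(v),\lambda(v)w),$$
with $\zeta:D_G\to V_G$ smooth and equivariant and $\lambda:D_G\to\mathbb C$ smooth and invariant. A map of this form is regular exactly when $\zeta$ is regular and $\lambda$ has no zeros.

Extend $\zeta$ to $D_F$ by Lemma 3.3. Since $D_F^{\rm sing}$ is a cone, $\lambda$ has an invariant logarithm on it, which we extend by (3.2.3). The same formula now defines a regular map on $\Sigma_{F\cup a}$, and by restriction on $\Sigma_F$. This completes the induction.

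Extend $z$ to a smooth equivariant map $\Sigma\to V$. All flats of rank at most $t=s+5$ have been treated, so by (3.2.2) $z$ is regular along $\Sigma^{(s+4)}$. It has no zeros there: on $\Sigma^T$ this holds by the first step, and elsewhere it holds because $z$ preserves isotropy groups. Put $f=z/|z|$. ∎

## 4. Removing The Small Orbits

A *Borel framing* of a $T$-manifold $X$ is a stable trivialization of the virtual bundle $\tau X-V$ over $X_{hT}$. The sphere $S$ has a standard one, given by $\tau S\oplus\mathbb R=S\times V$. The precise form of (0.4.1) is as follows.

**Theorem 4.1.** *There is a compact Borel framed $T$-manifold $Z$ with $\partial Z=\Sigma\sqcup S\sqcup X$, inducing the standard framing on $S$, such that:*

*(4.1.1) $\Gamma$ acts freely on $Z$, and every $T$-orbit in $X$ has dimension greater than $s$.*

*(4.1.2) For every flat $F$, each component of $Z^{H_F}$ has dimension $\dim V_F$.*

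We will first obtain a framing only near $\Sigma^{(s+3)}$. The next lemma extends it.

**Lemma 4.2.** *The restriction map*
$$KO^0\big(\Sigma_{hT},\Sigma^{(s+3)}_{hT}\big)\to KO^0\big(\Sigma_{hT},\Sigma^{(s)}_{hT}\big)$$
*is zero.*

*Proof.* Put $\bar T=T/\Gamma$, and let $M_j\subset M$ be the union of the $\bar T$-orbits of dimension at most $j$. Then $\Sigma_{hT}\simeq M_{h\bar T}$, and $\Sigma^{(j)}$ corresponds to $M_{j-\dim\Gamma}$.

Let $h$ denote $\mathbb Z_2$-graded complex $K$-theory of Borel constructions, and put $R=K^0(B\bar T)$. By [AS], $h=K_{\bar T}\otimes_{R(\bar T)}R$ on finite equivariant pairs, and $R$ is Noetherian and flat over $R(\bar T)$.

The $R$-module $h(M)$ is free. In case (2.0.1) this follows from the Thom isomorphism, applied to the collapse map at a fixed point. In case (2.0.2) it follows from the Leray–Hirsch theorem.

For a closed subgroup $L\subset\bar T$, let $I_L\subset R$ be generated by the $1-\chi$, where $\chi$ runs over the characters trivial on $L$. We first show that if $L$ has codimension $c$, then
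$$\operatorname{depth}\big(I_L,h(M_j,M_{j-1})\big)\ge c-j.\tag{4.2.1}$$
The module $K_{\bar T}(M_j,M_{j-1})$ is a sum of modules $R(\bar T)\otimes_{R(\bar T/H)}N_H$, with $H$ a subtorus of codimension $j$. Choose $c-j$ characters $\chi_i$ that are trivial on $L$ and independent on $H$. The ring $R(\bar T)$ is free over $R(\bar T/H)[\chi_i^{\pm1}]$, so each $1-\chi_i$ is a non-zero-divisor on this summand modulo the preceding ones. This persists after completion, proving (4.2.1). The same argument gives $\operatorname{depth}(I_L,h(M))\ge c$.

Suppose by induction on $j\ge0$ that $\operatorname{depth}(I_L,h(M,M_{j-1}))\ge c-j$ for all $L$. The module $h(M,M_j)$ is annihilated by a product of ideals $I_L$ with $c>j$, one for each equivariant cell. None of these ideals annihilates a nonzero element of $h(M,M_{j-1})$. Hence
$$h(M,M_j)\to h(M,M_{j-1})\quad\text{is zero.}\tag{4.2.2}$$
We obtain a short exact sequence
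$$0\to h(M,M_{j-1})\to h(M_j,M_{j-1})\to h(M,M_j)\to0.$$
With (4.2.1), it shows that the last term has depth at least $c-j-1$. This completes the induction.

Finally, a class in $KO^*$ with zero complexification is a multiple of $\eta$. By (4.2.2), each of the three restrictions in the lemma takes values in multiples of $\eta$. Since $\eta^3=0$ in $KO^*$, the composite is zero. ∎

*Proof of Theorem 4.1.*

**Step 1. A framing near $\Sigma_{\mathcal J}$.** Let $U$ be a compact invariant neighborhood of $\Sigma_{\mathcal J}$, with smooth boundary, on which the map $f$ of Theorem 3.1 is regular. Choose a smooth invariant map $\psi:\Sigma\to\mathbb R^k$ that separates orbits and whose differential is injective on the trivial component of every slice representation. One can embed $\Sigma$ in a representation and compose with generators of the invariant polynomials ([Sc]).

The map $e=(f,\psi):U\to S\times\mathbb R^k$ is injective, because $\psi$ separates orbits and $f$ is injective on each orbit. It is an immersion, because $df$ is injective on the orbit directions and on the nontrivial isotypic components, and $d\psi$ is injective on the remaining directions.

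By regularity, isotropy groups act trivially on the fibres of the normal bundle of $e$. This bundle, of rank $k$, therefore descends to $U/T$. By Corollary 2.4, after shrinking $U$ it has an invariant framing. This gives an equivariant isomorphism
$$\tau U\oplus\mathbb R^{k+1}\cong U\times(V\oplus\mathbb R^k).\tag{4.3}$$

**Step 2. A cobordism between neighborhoods.** Take a thin invariant tube $U\times D^k$ around $e(U)$. Since $f$ preserves isotropy groups, the projection to $S$ of the part $\partial U\times D^k$ misses $S_{\mathcal J}$. Let $\mathcal O$ be an invariant open neighborhood of $S_{\mathcal J}$ which misses that projection and retracts onto $S_{\mathcal J}$ by an equivariant deformation.

Write $S^k=\mathbb R^k\cup\infty$. The Pontryagin–Thom collapse of the tube is an invariant map
$$\Phi_0:\mathcal O\times S^k\to S^k,$$
or equivalently a map $\mathcal O/T\to\Omega^kS^k$.

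A point of $S_{\{a_0\}}$ has exactly one preimage under $f$, and $f$ is a local diffeomorphism there. So $\Phi_0$ has degree $\pm1$ over that point, and we choose the framing in Step 1 so that the degree is $1$. Since $\mathcal O/T$ is contractible, there is an invariant homotopy $\Phi$ from $\Phi_0$ to the projection onto $S^k$, keeping $\infty$ fixed.

The action on the target is trivial. So smoothing and Sard's theorem allow us to assume that $0$ is a regular value of $\Phi$, without changing the ends. Then
$$Z_0=\Phi^{-1}(0)\subset\mathcal O\times\mathbb R^k\times[0,1]$$
is an invariant submanifold with an invariant normal framing, and it projects properly to $\mathcal O$. Its ends are $U\cap f^{-1}(\mathcal O)$ and $\mathcal O$. It carries an equivariant framing which restricts to (4.3) on the first end and to the standard framing on the second.

**Step 3. Gluing.** By Lemma 4.2, the restriction of (4.3) to $\Sigma^{(s)}$ extends to a Borel framing of $\Sigma$. We may assume that the two framings agree on a neighborhood of $\Sigma^{(s)}$.

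Let $u\ge0$ be a smooth invariant function on $S$ whose zero set is the union $S^{(s)}$ of the orbits of dimension at most $s$. Let $Z_1\subset Z_0$ be the set where $u\le\delta$, for a small regular value $\delta$ of $u$ on $Z_0$ and on its ends. This is a compact manifold with corners. Its ends are small neighborhoods of $\Sigma^{(s)}$ and $S^{(s)}$.

Glue these ends to $\Sigma\times1$ and $S\times1$ in $(\Sigma\sqcup S)\times[0,1]$, and smooth the corners. The framings fit together to a Borel framing of the resulting manifold $Z$.

The third boundary $X$ consists of the level $u=\delta$ in $Z_0$ and the complements of the two neighborhoods. None of these contains an orbit of dimension at most $s$. Since $Z_0$ is cut out transversally from $\mathcal O\times\mathbb R^k\times[0,1]$ by an invariant map, $\Gamma$ acts freely on it and its fixed point sets have the dimensions in (4.1.2). ∎

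## 5. Manifolds Without Small Orbits

A *$\Gamma$-structure* on a manifold is a map to $B\Gamma$ together with a stable isomorphism of the tangent bundle with the pullback of $E\Gamma\times_\Gamma V$. For $\Gamma=1$ this is a stable framing. If $\Gamma$ acts freely on a Borel framed $T$-manifold, the quotient inherits a $\Gamma$-structure.

We now prove (0.4.2).

**Theorem 5.1.** *Let $X$ be a closed Borel framed $T$-manifold with $\dim X=\dim\Sigma$. Suppose that $\Gamma$ acts freely and that every $T$-orbit has dimension greater than $s$. Then the $n$-manifold $\bar X=X/\Gamma$, with its $\Gamma$-structure, is a boundary.*

*Proof.* **Step 1. The bordism class.** Split $T=\Gamma\times\bar T$. Every $\bar T$-orbit in $\bar X$ has dimension at least $s$. So a generic subtorus $T'\subset\bar T$ of rank $s$ acts on $\bar X$ with finite isotropy groups. Let $q$ be a common multiple of their orders, and let $\chi_1,\dots,\chi_s$ be a basis of the characters of $T'$.

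The character $\chi_i^q$ is trivial on all isotropy groups. So each orbit has an equivariant function into $\chi_i^q$ that does not vanish on it. By compactness, $\bar X$ maps equivariantly to the unit sphere $S_i$ in a finite sum of copies of $\chi_i^q$. Put $B_j=S_1\times\dots\times S_j$, with $B_0$ a point.

If $\Gamma$ is a circle, the same argument gives a $T$-map $X\to S(V')$, where $\Gamma$ acts on the complex representation $V'$ by scalars. In this case put $\mathbb P=S(V')/\Gamma$. If $\Gamma=1$, let $\mathbb P$ be a point. In both cases $V$ defines an equivariant vector bundle on $\mathbb P$. Subtract a trivial bundle to get a virtual bundle $\xi$ of rank $n$, and let $Q$ be the Thom spectrum $\mathbb P^{-\xi}$.

We work with spectra with $T'$-action in the Borel sense, so that homotopy classes of maps $\mathbb S\to A$ form the group $\pi_0(A^{hT'})$. The spectra $MU$ and $I$ carry the trivial action. The Pontryagin–Thom construction and the Borel framing give an equivariant map
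$$x_0:\mathbb S\to\bar X^{-\tau\bar X}\to Q\wedge(B_s)_+ .$$
Forgetting $B_s$ and the action, we get the bordism class $x\in\pi_0Q$ of $\bar X$ over $(\mathbb P,\xi)$. It suffices to prove that $x=0$.

**Step 2. Parity.** We claim that the homotopy groups of
$$\big(Q\wedge(B_j)_+\wedge I^{\wedge k}\wedge MU\big)^{hT'}\tag{5.2}$$
lie in degrees congruent to $n+j+k$ modulo $2$.

Filter $\mathbb P$ by linear subspaces and each $S_i$ by subspheres. Then $Q\wedge(B_j)_+$ is built by finitely many cofibre sequences from spectra $S^A\wedge(T'/L)_+$. Here $L=\ker(\chi_1^q,\dots,\chi_j^q)$ has codimension $j$, and $A$ is a virtual representation with $\dim A\equiv n\pmod 2$.

The homology of $I$ is free, of finite type and in odd degrees. So $\mathcal E=I^{\wedge k}\wedge MU$ is a product of $MU$-modules $\Sigma^dMU$ with $d\equiv k\pmod2$. The Thom isomorphism and duality for the orbit $T'/L$ give
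$$\pi_i\big(S^A\wedge(T'/L)_+\wedge\mathcal E\big)^{hT'}\cong\mathcal E^{\dim A+j-i}(BL).$$
The claim follows from Theorem 1.7.

**Step 3. Raising the filtration.** Suppose that $k<s$ and that we have an equivariant map
$$x_k:\mathbb S\to Q\wedge(B_{s-k})_+\wedge I^{\wedge k}.$$
Project to $B_{s-k-1}$ and then apply the unit of $MU$. The result lies in $\pi_0$ of (5.2) for $j=s-k-1$, and it comes from $\pi_0$ of (5.2) for $j=s-k$. By Step 2, one of these two groups is zero. So the projection of $x_k$ lifts to a map
$$x_{k+1}:\mathbb S\to Q\wedge(B_{s-k-1})_+\wedge I^{\wedge(k+1)}.$$

After $s$ steps, $x$ lies in the image of $\pi_0(Q\wedge I^{\wedge s})$. The spectrum $\Sigma^nQ$ is connective and $s=g(n)$. So $x=0$ by the definition of $g$. ∎

## 6. Proof of Theorems A and B

*Proof of Theorem B.* Since the symmetry rank is at most $[\frac{n+1}2]$, the hypothesis forces $n\ge6$. Take $Z$ and $X$ from Theorem 4.1. By Theorem 5.1, $X/\Gamma$ bounds a compact manifold $W'$ with a $\Gamma$-structure. Then
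$$W=Z/\Gamma\cup_{X/\Gamma}W'$$
is a cobordism with $\Gamma$-structure between $M$ and $S/\Gamma$.

*Case 1: $M\simeq\mathbb CP^m$.* The maps of $M$ and $S/\Gamma$ to $B\Gamma=\mathbb CP^\infty$ compress to a homotopy equivalence $M\to\mathbb CP^m$ and to the identity of $\mathbb CP^m$. Since $\dim W=2m+1$, the map $W\to\mathbb CP^\infty$ compresses into $\mathbb CP^m$ relative to the boundary. The stable tangent bundle of $W$ is pulled back along this map. So $W$ is a normal cobordism, and Theorem 1.2 gives (0.1.1).

*Case 2: $M$ is a homotopy sphere.* Now $W$ is stably framed, and the framing extends over the disc bounded by $S$. So $M$ bounds a stably parallelizable manifold with the same signature as $W$. If $n\not\equiv3\pmod4$, Theorem 1.1 gives (0.1.2). If $n\equiv3\pmod4$, it does so once we know that $\operatorname{sign}W=0$, which is proved in Section 7. ∎

*Proof of Theorem A.* By Theorem 1.6, we can choose $n(\epsilon)\ge10$ so that $g(n)+7\le\epsilon n$ for all $n\ge n(\epsilon)$. By Theorem 1.5, $M$ is homotopy equivalent to $S^n$ or $\mathbb CP^{n/2}$. Apply Theorem B. ∎

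## 7. Proof of Theorem B For $n\equiv3\pmod4$

It remains to show that $W=Z\cup_XW'$ has signature zero when $\Gamma=1$ and $n\equiv3\pmod4$. The torus need not act on $W'$, so we compare $W'$ with a filling on which it does act.

Choose a circle $C\subset T$ that acts on $X$ with finite isotropy groups, and put
$$P=(X\times D^2)/C .$$
This is a compact orbifold with boundary $X$, and we orient it so that it induces the same orientation on $X$ as $W'$. The action of $T$ extends to $P$, and all its orbits have dimension at least $s\ge2$. Novikov additivity, which holds for rational homology manifolds, gives
$$\operatorname{sign}W=\operatorname{sign}(W'\cup-P)+\operatorname{sign}(Z\cup P).$$
We show that both terms vanish.

**Lemma 7.1.** *$\operatorname{sign}(W'\cup-P)=0$.*

*Proof.* We use the following observation. Let $T$ act without fixed points on a compact oriented orbifold $B$. Then $H_T^*(B,\partial B;\mathbb C)$ is a torsion module over $H^*(BT;\mathbb C)$, and integration is a module map to $H^*(BT;\mathbb C)$. So every class with an equivariant extension integrates to zero. The same holds for a non-orientable $B$ with coefficients twisted by the orientation.

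By Kawasaki's theorem [Ka], the signature of a closed oriented orbifold is the integral of the $L$-class plus a sum of integrals over the twisted sectors. The latter integrands are characteristic classes of the tangent bundles of the sectors and of the eigenbundles of their normal bundles.

Here the sectors are the components of the closed orbifolds $X^\gamma/C$, for $1\ne\gamma\in C$. The torus acts on them without fixed points, and the bundles are equivariant. So their contributions vanish.

Since $W'$ is framed, the remaining integral is, up to sign, that of the $L$-class of $P$ relative to the framing of $X$. This framing comes from a Borel framing. So the top-degree part of the relative $L$-class of $\tau P-V$ gives an equivariant extension in $H_T^{n+1}(P,X)$, and this integral vanishes too. ∎

**Lemma 7.2.** *$\operatorname{sign}(Z\cup P)=0$.*

*Proof.* Let $Y$ be obtained from $Z\cup P$ by coning off the boundary spheres $\Sigma$ and $S$. It is a closed oriented rational homology manifold with a $T$-action, and it has the same signature as $Z\cup P$.

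The numbers $\dim V_\emptyset$ and $\dim V_{\{a_0\}}$ are even and differ by $2$. Let $F$ be whichever of these two flats has $\dim V_F\equiv2\pmod4$. The torus $H_F$ has corank at most one, so it has no fixed point in $P$. Choose a circle in $H_F$ with the same fixed point set $Y_0$ in $Y$. By (4.1.2) and Theorem 1.3, every component of $Y_0$ is a closed orientable homology manifold of dimension $\dim V_F$.

Consider the real Serre spectral sequence of $Y_{hS^1}\to BS^1$, and invert the generator $u\in H^2(BS^1)$. Its pages are $A_i[u^{\pm1}]$, where $A_2=H^*(Y)$ and $A_{i+1}$ is the homology of $A_i$ under a derivation $d_i$ that lowers degree.

Integration over $Y$ vanishes on the image of $d_i$ for degree reasons. So, inductively, $\ker d_i=(\operatorname{im}d_i)^\perp$ for the Poincaré pairing, and the pairing descends to a nondegenerate one on $A_{i+1}$. The signature in the middle degree is unchanged.

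By the localization theorem, $A_\infty^{\rm even}$ is the graded algebra of a multiplicative filtration on $H^{\rm even}(Y_0)$. Integration on the top graded piece defines a functional $\phi$ on $H^{\rm even}(Y_0)$. The form $(a,b)\mapsto\phi(ab)$ is nondegenerate, because its associated graded form is. The filtration step just below the middle is isotropic, and its orthogonal complement is the middle step. So this form has signature $\operatorname{sign}Y$.

The classes of degree greater than $\frac12\dim V_F$ have pairwise zero products. Since $\frac12\dim V_F$ is odd, Poincaré duality shows that they span half of $H^{\rm even}(Y_0)$. Hence the signature is zero. ∎

This completes the proof of Theorem B.
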